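\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.25cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\F}{\mathcal{F}}

\begin{document}

\title[Value-Distribution below the Logarithmic Scale]{Value-Distribution of Automorphic $L$-functions below the Logarithmic Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\mathrm{GL}_d(\mathbb{A}_{\mathbb{Q}})$ with unitary central character. Known comparisons of the values $\frac{L'}{L}(1+it,\pi\otimes\chi_D)$, $|D|\le N$, with a random Euler product stop at a scale of about $1/\log N$. We prove a local limit theorem, in total variation and on average over $t$ in a fixed interval, at the scale $(\log N)^{-A}$ for every $A$. For $\log\zeta(\sigma+i\tau)$ the corresponding theorem holds on every line $\frac12<\sigma\le1$, and it gives a subexponential bound in the Bohr--Courant denseness theorem for almost every target. At most points of a strip we also improve the discrepancy by a power of $\log N$ and, for $d\le2$, find values of $\Re\frac{L'}{L}$ smaller than any power of $1/\log N$. All results are unconditional.
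\end{abstract}

\maketitle

\section{Introduction}

For fixed $\sigma>\frac12$, Bohr and Jessen \cite{BJ} found the limiting distribution of $\log\zeta(\sigma+i\tau)$ for $\tau\in[T,2T]$. It is the law of the logarithm of a random Euler product, and a basic problem is to decide how accurate this model is. Lamzouri, Lester and Radziwi\l\l\ \cite{LLR} bounded the discrepancy between the two distributions by $O((\log T)^{-\sigma})$ for $\frac12<\sigma<1$. Similar bounds were then obtained for cusp forms by Mine \cite{Mi}, for characters of prime modulus by Lamzouri and Languasco \cite{LL}, and for quadratic characters by Hamieh and McClenagan \cite{HM}.

Akbary and Hamieh \cite{AH} treated the quadratic twists of a cuspidal automorphic representation $\pi$ of $\mathrm{GL}_d(\mathbb{A}_{\mathbb{Q}})$ with unitary central character. We fix such a $\pi$ throughout. Let $\alpha_{j,\pi}(p)$ be its Satake parameters, and put $\lambda_\pi(p^k)=\sum_j\alpha_{j,\pi}(p)^k$. For a completely multiplicative function $\omega$ we set
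\[
L(s,\pi,\omega)=\prod_p\prod_{j=1}^d\left(1-\alpha_{j,\pi}(p)\omega(p)p^{-s}\right)^{-1}.
\]
Let $D$ be uniformly distributed on the set $\F(N)$ of fundamental discriminants with $|D|\le N$, and write $L(s,\pi\otimes\chi_D)=L(s,\pi,\chi_D)$. The model for $\chi_D$ is the completely multiplicative function $\X$ of \cite{GS}. Its values $\X_p$ are independent, with
\[
\PP(\X_p=1)=\PP(\X_p=-1)=\frac{p}{2(p+1)},\qquad \PP(\X_p=0)=\frac1{p+1}.
\]
The discrepancy at $s$ is
\[
\mathbb{D}_s(N)=\sup_{\mathcal R}\left|\PP\left(\frac{L'}{L}(s,\pi\otimes\chi_D)\in\mathcal R\right)-\PP\left(\frac{L'}{L}(s,\pi,\X)\in\mathcal R\right)\right|,
\]
where $\mathcal R$ runs over rectangles with sides parallel to the axes. We call $t\in\R$ \emph{exceptional} if $\pi\cong\tilde\pi\otimes|\det|^{2it}$, with the convention that $\lambda_\pi(p)p^{-it}$ is then real. There is at most one exceptional number.

\begin{thm}\cite[Theorems 1.2 and 1.5]{AH}\label{AHthm}
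Suppose that $|\alpha_{j,\pi}(p)|\le p^\theta$ for some $\theta<\frac14$. For fixed $t$ we have
\[
\mathbb{D}_{1+it}(N)\ll\frac{(\log\log N)^2}{\log N}.
\]
If $t$ is exceptional, the same bound holds for $\min_{D\in\F(N)}\left|\frac{L'}{L}(1+it,\pi\otimes\chi_D)\right|$.
\end{thm}

Under GRH, Dong, Feng and Wang \cite[Theorem 4]{DFW} recently obtained the bound $O((\log N\log\log N)^{-\sigma})$ for the discrepancy of $L(\sigma,\chi_D)$. These results all stop at about the same scale, and for the same reason. Whether a value on the line $\Re(s)=1$ lies in a given square of side $\delta$ depends on the individual signs $\chi_D(p)$ for $p$ up to about $1/\delta$. Once $\delta<(\log N)^{-1-\epsilon}$, there are far more patterns of signs than there are discriminants, and the signs cannot be independent.

In this paper we show that the model nevertheless remains correct at the scale $(\log N)^{-A}$, for every $A$. For random vectors $Z,Z'$ in $\R^k$ we define the \emph{total variation at scale $\delta$} by
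\[
\V_\delta(Z,Z')=\frac1{\delta^{k}}\int_{\R^k}\left|\PP\left(Z\in z+[-\tfrac\delta2,\tfrac\delta2]^k\right)-\PP\left(Z'\in z+[-\tfrac\delta2,\tfrac\delta2]^k\right)\right|dz.
\]
The trivial bound is $2$. A bound $o(1)$ means that the two probabilities are asymptotically equal for almost all cubes of side $\delta$, weighted by the law of $Z'$. Deleting coordinates does not increase $\V_\delta$. We write $J^mF=(F,F',\dots,F^{(m-1)})$, and we put
\[
\sigma_\pi=1-\frac1{\max(11d,\,d^2+1)},
\]
except that $\sigma_\pi=\frac12$ when $\pi$ is trivial.

\begin{thm}\label{main}
Let $\sigma_\pi<\sigma\le1$, and let $I$ be a compact interval containing no exceptional number. Let $m\ge1$, $A\ge1$ and $\delta=(\log N)^{-A}$. There is $c>0$ such that
\[
\int_I\V_\delta\left(J^m\log L(\sigma+it,\pi\otimes\chi_D),\,J^m\log L(\sigma+it,\pi,\X)\right)dt\ll(\log N)^{-c}.
\]
In particular, this bound holds with $\frac{L'}{L}$ in place of $J^m\log L$.
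\end{thm}

\begin{cor}\label{cor-twists}
For almost every pair $(t,z)\in\R\times\C$ such that the density of $\frac{L'}{L}(1+it,\pi,\X)$ is positive at $z$, and for every $A$, we have
\[
\min_{D\in\F(N)}\left|\frac{L'}{L}(1+it,\pi\otimes\chi_D)-z\right|\ll(\log N)^{-A}.
\]
If $d\le2$ and $t$ is not exceptional, this density is positive everywhere.
\end{cor}

In the setting of Bohr and Jessen, the average over $t$ is already part of the family. Thus no further average is needed.

\begin{thm}\label{vertical}
Let $\tau$ be uniformly distributed on $[T,2T]$, and let the $\X_p$ now be independent and uniformly distributed on the unit circle. Let $\sigma_\pi<\sigma\le1$, $m\ge1$, $A\ge1$ and $\delta=(\log T)^{-A}$. There is $c>0$ such that
\[
\V_\delta\left(J^m\log L(\sigma+i\tau,\pi),\,J^m\log L(\sigma,\pi,\X)\right)\ll(\log T)^{-c}.
\]
For the Riemann zeta function this holds for every $\frac12<\sigma\le1$.
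\end{thm}

Bohr and Courant \cite{BC} proved that the values $\zeta(\sigma+i\tau)$ are dense in $\C$. Voronin extended this to derivatives, and he bounded the first $\tau$ that gives accuracy $\epsilon$ by a double exponential in a power of $1/\epsilon$ \cite{Vo}. For $m=1$ and $\sigma<1$, the discrepancy bound of \cite{LLR} gives $\tau\le\exp(C\epsilon^{-2/\sigma})$.

\begin{cor}\label{cor-zeta}
Let $\frac12<\sigma\le1$ and $m\ge1$. For almost every $z\in\C^m$, the least $\tau\ge2$ with $|J^m\zeta(\sigma+i\tau)-z|\le\epsilon$ is at most $\exp(\epsilon^{-o(1)})$ as $\epsilon\to0$.
\end{cor}

If $s$ is allowed to vary in two dimensions, then both parts of Theorem \ref{AHthm} have much stronger analogues.

\begin{thm}\label{disc}
Let $\sigma_\pi<\sigma<1$ and $\epsilon>0$, let $I$ be as in Theorem \ref{main}, and put $K=[\sigma,1]+iI$. Then
\[
\iint_K\mathbb{D}_s(N)\,d^2s\ll(\log N)^{-\frac{3\sigma}2+\epsilon}.
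\]
\end{thm}

\begin{thm}\label{small}
Let $d\le2$, and let $x$ be any real number, for instance $x=0$. For almost every $s$ in the strip $\sigma_\pi<\Re(s)<1$, and for every $A$, we have
\[
\min_{D\in\F(N)}\left|\Re\frac{L'}{L}(s,\pi\otimes\chi_D)-x\right|\ll(\log N)^{-A}.
\]
\end{thm}

\begin{remarks}
(i) No hypothesis on the Satake parameters is made.

\noindent(ii) For quadratic twists, we do not improve Theorem \ref{AHthm} at any prescribed point, and Corollary \ref{cor-twists} says nothing about a prescribed $z$. Our general principle, Theorem \ref{curves}, cannot reach a prescribed pair $(t,z)$, since its hypotheses survive the deletion of all curves that pass near that pair.

\noindent(iii) The exponent $c$ depends on $A$. We expect Theorems \ref{main} and \ref{vertical} to hold when $1/\delta$ is a small power of $N$ or $T$, but we have not proved this.
\end{remarks}

The idea of the proof is to regard $t\mapsto\log L(\sigma+it,\pi\otimes\chi_D)$ as a random smooth curve. The moment method of \cite{LLR} and \cite{AH} controls its value only at a logarithmic scale, but at that scale it controls any fixed number of derivatives jointly. We prove this in Sections \ref{prelim}--\ref{char}. In Section \ref{sec-curves} we show that coarse equidistribution of many derivatives forces fine equidistribution of a few of them, at most $t$. The key input is the restricted projection theorem of Gan, Guo and Wang \cite{GGW}. It concerns real-valued polynomials, so we apply it to one coordinate of the curve at a time, conditionally on the others. Theorems \ref{main} and \ref{vertical} and their corollaries follow in Section \ref{proof-main}. In Section \ref{proof-disc} we deduce Theorem \ref{disc} from a form of Bessel's inequality. In Section \ref{proof-small} we obtain Theorem \ref{small} by applying Section \ref{sec-curves} to level curves.

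The scheme of first reaching almost full dimension by a projection theorem, and then deducing equidistribution, is borrowed from homogeneous dynamics \cite{LMW}. Related estimates for families of smooth plane curves are due to Zahl \cite{Za}.

\subsection*{Conventions and Notation}
Logarithms of $L$-functions are defined by continuation along horizontal lines, which is possible for almost all $\Im(s)$. We identify $\C$ with $\R^2$. Cubes and boxes are parallel to the axes unless we say otherwise, $|E|$ is the volume of $E$, and $\psi_\delta$ is the uniform probability density on $[-\frac\delta2,\frac\delta2]^k$. Thus $\V_\delta=\|(\mu-\nu)*\psi_\delta\|_1$ for vectors with laws $\mu$ and $\nu$. The largest modulus of a coefficient of a polynomial $Q$ is $\|Q\|$. The positive constants $c$, $C$ and all implied constants may depend on the fixed data.

\section{Preliminary Results}\label{prelim}

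We treat two families together. In the \emph{quadratic family}, $\omega=\chi_D$. In the \emph{vertical family}, $\omega(n)=n^{-i\tau}$ with $\tau$ uniform on $[N,2N]$. In each case $\X$ is the corresponding model, and
\begin{equation}\label{orth}
\E\left[\omega(a)\overline{\omega(b)}\right]=\E\left[\X_a\overline{\X_b}\right]+O(N^{-\frac14})\qquad(a,b\le N^{\frac18}).
\end{equation}
For the quadratic family see \cite[Lemma 4.1 and page 1017]{GS}. For the vertical family it follows by integration. A compact subset $K$ of $\{\sigma_\pi<\Re(s)\le1\}$ is called \emph{admissible} if we are in the vertical family, or if no $s\in K$ has exceptional imaginary part.

We shall use the bound $|\alpha_{j,\pi}(p)|\le p^\vartheta$ with $\vartheta=\frac12-\frac1{d^2+1}$ (see \cite{RS} and \cite[Section 2.1]{HT}). Note that $\sigma_\pi\ge\frac12+\vartheta$.

\subsection{Prime Number Sums}

\begin{lem}\label{pnt}
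We have $\sum_{p\le x}(\log p)|\lambda_\pi(p)|^2\sim x$. If there is no exceptional number, then $\sum_{p\le x}(\log p)\lambda_\pi(p)^2=o(x)$.
\end{lem}

\begin{proof}
The function $L(s,\pi\times\tilde\pi)$ is holomorphic and nonzero on $\Re(s)\ge1$ apart from a simple pole at $1$. If $\pi'$ is unitary and cuspidal, and is not of the form $\pi\otimes|\det|^{iy}$, then $L(s,\pi\times\tilde\pi')$ has neither zeros nor poles there \cite{JS,Sh}. We apply the Wiener--Ikehara theorem to $\Lambda|\lambda_\pi|^2$ and to $\Lambda|\lambda_\pi+z\lambda_{\pi'}|^2$ with $z=1,i$. This gives
\[
\sum_{n\le x}\Lambda(n)|\lambda_\pi(n)|^2\sim x,\qquad\sum_{n\le x}\Lambda(n)\lambda_\pi(n)\overline{\lambda_{\pi'}(n)}=o(x).
\]
It remains to show that the terms $n=p^k$ with $k\ge2$ contribute $o(x)$ to the first sum. For $k>d^2+1$ this follows from the bound on the Satake parameters.

For each smaller $k$ we use a simple power sieve, an idea taken from Jiang \cite{Ji}. Let $q$ be a product of $r$ distinct primes that are $1$ modulo $k$ and unramified for $\pi$. Taking $\pi'=\pi\otimes\chi$ for the non-principal $\chi$ modulo $q$, we see that the first sum is equidistributed among the reduced classes modulo $q$. The $k$-th powers occupy a proportion $k^{-r}$ of these classes, and $r$ is arbitrary.
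\end{proof}

\begin{lem}\label{variance}
Let $K$ be admissible and let $n$ be fixed. For large $x$, for $\sigma+it\in K$, and for all complex polynomials $Q$ of degree at most $n$,
\[
\sum_{x<p\le2x}(\log p)\,\E\left[\Re^2\left(Q\left(\log\tfrac px\right)\lambda_\pi(p)p^{-it}\X_p\right)\right]\gg x\|Q\|^2.
\]
\end{lem}

\begin{proof}
Let $\|Q\|=1$. We use Lemma \ref{pnt}, partial summation and the identity $2\Re^2z=|z|^2+\Re(z^2)$. In the vertical family, or if there is no exceptional number, the sum is $\frac x2\int_1^2|Q(\log v)|^2dv+o(x)$. Otherwise let $t_0$ be exceptional. Then the sum is
\[
x\int_1^2\Re^2\left(Q(\log v)(xv)^{i(t_0-t)}\right)dv+o(x).
\]
Since $t\ne t_0$, the functions $y^je^{\pm i(t_0-t)y}$ are linearly independent, and so the integral is positive. It is bounded below because $Q$, $t$ and $x^{i(t_0-t)}$ range over compact sets.
\end{proof}

\subsection{Short Dirichlet polynomials}

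Fix a smooth function $\phi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. We set
\[
Y=\exp\left((\log\log N)^2\right),\qquad R(s,\omega)=\sum_{p^k}\frac{\lambda_\pi(p^k)\omega(p)^k}{kp^{ks}}\,\phi\left(\frac{p^k}Y\right).
\]
Any fixed negative power of $Y$ is $O((\log N)^{-B})$ for every $B$.

\begin{lem}\label{short}
Let $K$ be admissible. Outside an event of probability $O(N^{-c})$, we have for each fixed $n$
\begin{equation}\label{approx}
J^n\log L(s,\pi,\omega)=J^nR(s,\omega)+O(Y^{-c})\qquad(s\in K).
\end{equation}
Moreover, $\E|J^n\log L(s,\pi,\X)-J^nR(s,\X)|\ll Y^{-c}$ on $K$, and every fixed moment of $\sup_K|J^nR(s,\omega)|$ is bounded.
\end{lem}

\begin{proof}
Fix $\sigma_1$ with $\sigma_\pi<\sigma_1<\min_K\Re(s)$. Let $\mathcal S$ be a set of primitive characters of conductor at most $M$. By \cite[Theorem 1.1]{HT}, the functions $L(s,\pi\times\chi)$ with $\chi\in\mathcal S$ have in total
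\[
O_{\pi,\epsilon}\left(\left(|\mathcal S|^4(MT)^{6.15d}\right)^{1-\sigma_1+\epsilon}\right)
\]
zeros with $\Re(s)\ge\sigma_1$ and $|\Im(s)|\le T$. They differ from $L(s,\pi,\chi)$ only by Euler factors at the ramified primes of $\pi$, whose logarithms are bounded on $\Re(s)\ge\frac12$. If $\pi$ is trivial, we use instead the bound $O(N^{1-c}T^C)$ for quadratic characters \cite[Theorem 3]{HB} and the bound $O(T^{1-c})$ for $\zeta$ \cite[Chapter IX]{Ti}.

Now $Y=N^{o(1)}$ and $4+6.15d<11d$. So in both families, outside an event of probability $O(N^{-c})$, the function $L(s,\pi,\omega)$ has no zero or pole with $\Re(s)\ge\sigma_1$ and $|\Im(s)|\le3Y$. By the convexity bound and the Borel--Carath\'eodory inequality, its logarithm is then $O_\epsilon(\log N)$ for $\Re(s)\ge\sigma_1+\epsilon$ and $|\Im(s)|\le2Y$. We have
\[
R(s,\omega)=\frac1{2\pi i}\int_{(2)}\log L(s+w,\pi,\omega)\,\widetilde\phi(w)Y^w\,dw,
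\]
where the Mellin transform $\widetilde\phi$ decays rapidly and has a simple pole of residue $1$ at $0$. We truncate at $|\Im(w)|=Y$ and move the contour slightly to the left of $0$. This proves \eqref{approx} for $n=1$ on a neighbourhood of $K$, and Cauchy's formula gives the general case.

For $\Re(s)>\frac12+\vartheta$, the terms with $k\ge2$ are absolutely summable and the coefficients with $k=1$ are square summable. In both cases the tail beyond $Y/2$ is $O(Y^{-c})$. As the $\X_p$ are independent and symmetric, the second assertion follows, and Khintchine's inequality bounds the moments of $R(s,\X)$ near $K$. The last assertion now follows from \eqref{orth} and Cauchy's formula.
\end{proof}

\section{The Random Model}\label{model}

We need the decay of the characteristic function in a form that allows a small perturbation of the coefficients.

\begin{prop}\label{decay}
Let $K$ be admissible, and fix $n\ge1$ and $\epsilon>0$. Let $s\in K$, let $Q$ be a polynomial of degree at most $n$, and put $u=\|Q\|$. Suppose that $b(p^k)\ll u(\log p^k)^n$ for all $p^k$, and that $b(p)=Q(\log p)+O(u^{1-\epsilon})$ for $p\le u^5$. Then
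\[
\E\exp\bigg(i\Re\sum_p\sum_{k\ge1}\frac{b(p^k)\lambda_\pi(p^k)\X_p^k}{p^{ks}}\bigg)\ll\exp(-u^c).
\]
\end{prop}

\begin{proof}
We may assume that $u$ is large. Put $\sigma=\Re(s)$ and $\vartheta'=\frac14+\frac\vartheta2$. Choose any $x$ with $x^{\sigma-\vartheta'}\asymp u$, so that $u\le x\le u^5/2$.

The expectation is a product over primes. Let $\theta_p$ be the real part of the sum of the terms with $k$ odd. Since $\X_p$ and $-\X_p$ have the same law, the factor at $p$ has modulus at most $\E|\cos\theta_p|$. For $x<p\le2x$ we have $\theta_p\ll x^{\vartheta-\vartheta'}(\log x)^n=o(1)$, so this is at most $\exp(-\frac14\E\theta_p^2)$.

Now $\|Q(\log x+\cdot)\|\gg u(\log x)^{-n}$, and the terms with $k\ge3$ contribute $O(ux^{-3/2}(\log x)^n)$ to $\theta_p$. Hence Lemmas \ref{pnt} and \ref{variance} give
\[
\sum_{x<p\le2x}\E\theta_p^2\ge\frac{cu^2x^{1-2\sigma}}{(\log x)^{2n+1}}-O\left(u^{2-2\epsilon}x^{1-2\sigma}+\frac{u^2(\log x)^{2n}}{x^2}\right)\gg\frac{x^{1-2\vartheta'}}{(\log x)^{2n+1}}.
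\]
The result follows because $\vartheta'<\frac12$.
\end{proof}

Let $\nu_{n,s}$ be the law of $J^n\log L(s,\pi,\X)$. Its characteristic function at $\xi\in\C^n$ is the expectation in Proposition \ref{decay} with
\begin{equation}\label{Qxi}
Q(y)=\sum_{j<n}\overline{\xi_j}(-y)^j,\qquad b(p^k)=\frac{Q(\log p^k)}k.
\end{equation}
By Fourier inversion, $\nu_{n,s}$ has a density $M_{n,s}(z)$ that is continuous on $K\times\C^n$. This density and its gradient in $z$ are bounded there.

\begin{lem}\label{positive}
If $d\le2$ and $K$ is admissible, then $M_{n,s}(z)>0$ for all $s\in K$ and $z\in\C^n$.
\end{lem}

\begin{proof}
We use a convolution argument from \cite{JW}, as is done in one dimension in \cite[Section 8]{AH}. Divide the primes into two classes, according to the parity of the $j$ with $2^j<p\le2^{j+1}$. The sum over each class has a continuous density, by the proof of Proposition \ref{decay}. It suffices to show that each sum has full support. Both densities are then positive on dense open sets, so their convolution is positive everywhere.

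Fix one class, and write the term at $p$ as $v_p\X_p+r_p(\X_p)$, where $\sum|v_p|^2$ and $\sum\sup|r_p|$ converge. For $d\le2$ we have $\sum_{p\le x}(\log p)|\lambda_\pi(p)|^4\ll x$, by the adjoint lift \cite{GJ}. So Lemma \ref{variance} and H\"older's inequality give, for every $\xi\ne0$,
\[
\sum_{x<p\le2x}\E\left|\Re\left(\overline\xi\cdot v_p\X_p\right)\right|\gg_\xi\frac1{\log x}.
\]
Thus the sum over the whole class diverges.

Given $0<\epsilon<1$, choose $y$ with $\sum_{p>y}(|v_p|^2+\sup|r_p|)<\epsilon^2$. Consider the finite sums $\sum_{p>y}a_pv_p$, with $a_p$ in the convex hull of the support of $\X_p$. They form a convex set that lies in no half-space, so they fill $\C^n$. If we replace the $a_p$ by independent points of the support with means $a_p$, such a sum moves by at most $\epsilon$ in $L^2$.

Therefore any $z$ is within $O(\epsilon)$ of a point in the support of the sum over $p\le y'$, for some $y'>y$. The remaining terms are independent of these, and their sum is $O(\epsilon)$ with probability at least $\frac12$. This proves that the support is $\C^n$.
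\end{proof}

\section{The Characteristic Function}\label{char}

The next result is a version of the moment method of \cite{LLR} and \cite{AH}.

\begin{prop}\label{compare}
Fix $\sigma_\pi<\sigma\le1$, $0<\epsilon<\sigma$ and $B,C>0$, and put $U=(\log N)^{\sigma-\epsilon}$. Let $F(\omega)=\Re\sum_na(n)\omega(n)$, where $a(n)$ is supported on prime powers $n\le Y$ and $|a(n)|\le U(\log Y)^C|\lambda_\pi(n)|n^{-\sigma}$. Then
\[
\E e^{iF(\omega)}=\E e^{iF(\X)}+O\left((\log N)^{-B}\right).
\]
\end{prop}

\begin{proof}
Let $k=\lfloor\log N/(32\log Y)\rfloor$. Since $1\le1/\sigma\le2$, Lemma \ref{pnt} gives
\[
S:=\sum_p|a(p)|^{1/\sigma}+\sum_p\sum_{j\ge2}|a(p^j)|\ll U^{1/\sigma}(\log Y)^{2C+1}=o(k).
\]
The higher prime powers and the primes with $|a(p)|>1$ contribute at most $S$ to $|F|$. The other primes satisfy $\sum|a(p)|^2\le S$. By Khintchine's inequality,
\[
\left(\E F(\X)^{2k}\right)^{1/2k}\ll S+\sqrt{kS}=o(k),
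\]
and so $\E F(\X)^{2k}/(2k)!\ll e^{-k}$.

Since $\sum|a(n)|\le Y^2$, it follows from \eqref{orth} that $\E F(\omega)^j=\E F(\X)^j+O(N^{-1/8})$ for $j\le2k$. We conclude by the inequality $|e^{iy}-\sum_{j<2k}(iy)^j/j!|\le y^{2k}/(2k)!$.
\end{proof}

\begin{cor}\label{coarse}
Let $K$ be admissible, let $n$ be fixed, and put $\rho=(\log N)^{-1/2}$. The following hold uniformly for $s\in K$.
\begin{enumerate}
\item[(a)] For every cube $\mathcal R\subset\C^n$ of side $\rho$, we have $\PP(J^nR(s,\omega)\in\mathcal R)\ll\rho^{2n}$.
\item[(b)] For every box $\mathcal R$ with sides at most $1$, we have $\PP(J^nR(s,\omega)\in\mathcal R)=\nu_{n,s}(\mathcal R)+O(\rho^{1/2})$.
\end{enumerate}
\end{cor}

\begin{proof}
By \eqref{Qxi}, Proposition \ref{compare} and Lemma \ref{short}, the characteristic functions of $J^nR(s,\omega)$ and $\nu_{n,s}$ differ by $O(\rho^B)$ on $|\xi|\le1/\rho$, for every $B$. By Proposition \ref{decay}, the former therefore has bounded $L^1$-norm on this ball.

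For (a), we majorize $\mathbf 1_{\mathcal R}$ by a function of integral $O(\rho^{2n})$ whose Fourier transform is supported in the ball. For (b), we enlarge or shrink $\mathcal R$ by $\rho^{1/2}$ and mollify at that scale. The frequencies outside the ball then contribute $O(\rho^B)$, and the boundary contributes $O(\rho^{1/2})$ because $M_{n,s}$ is bounded.
\end{proof}

\section{Random Curves}\label{sec-curves}

This section contains no arithmetic. Its purpose is to prove the following principle.

\begin{thm}\label{curves}
Let $I$ be a compact interval and let $q\ge1$. For each $\rho$ in a subset of $(0,1)$ accumulating at $0$, let $f=f_\rho:I\to\R^q$ be a random $C^\infty$ curve, defined on a measure space of total mass at most $1$. Let $\mu_{n,t}$ be the law of $J^nf(t)$. Suppose that, for every $n\ge1$ and $\epsilon>0$,
\begin{enumerate}
\item[(i)] $\E\|f\|_{C^n(I)}\ll_n1$;
\item[(ii)] $\mu_{n,t}(Q)\ll_{n,\epsilon}\rho^{qn-\epsilon}$ for all $t\in I$ and all cubes $Q\subset\R^{qn}$ of side $\rho$.
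\end{enumerate}
Then for every $m\ge1$ and $0<\beta\le1\le A$ there is $\eta>0$ such that
\[
\int_I\left\|\mu_{m,t}*(\psi_{\rho^A}-\psi_{\rho^\beta})\right\|_1dt\ll\rho^\eta.
\]
\end{thm}

\subsection{The Projection Theorem}

Let $1\le m<n$. For $x=(x_0,\dots,x_{n-1})$ we put
\[
P_x(\theta)=\sum_{j<n}\frac{x_j\theta^j}{j!},\qquad\Pi_\theta x=J^mP_x(\theta).
\]
For $x\in\R^n$, the coordinates of $\Pi_\theta x$ are the inner products of $x$ with the first $m$ derivatives of the moment curve $(\theta,\theta^2/2!,\dots,\theta^n/n!)$.

\begin{thm}\cite[Theorem 2.1]{GGW}\label{GGWthm}
Let $0<\alpha<m$ and $\eta>0$. For each $\theta$ in a $\delta$-net of $[-1,1]$, tile $\R^n$ by rotated boxes that have $n-m$ sides of length $1$ spanning $\ker\Pi_\theta$ and $m$ sides of length $\delta$. Let $\mathbb W$ be a collection of boxes from these tilings. Let $\mu$ be a measure on the unit ball that gives mass at most $\kappa r^\alpha$ to every ball of radius $r>0$. If each point of the support of $\mu$ lies in at least $\delta^{\eta-1}$ boxes of $\mathbb W$, then
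\[
\#\mathbb W\gg_{n,\alpha,\eta}\mu(\R^n)\,\kappa^{-1}\delta^{-1-\alpha+10^{10n}\sqrt\eta}.
\]
\end{thm}

\begin{lem}\label{projection}
For $0<\epsilon<1$ there is $\eta=\eta(n,\epsilon)>0$ with the following property. Let $\nu$ be a measure on a ball of radius $\frac12$ in $\R^n$, with $\nu(S)\le\kappa r^m$ for all cubes $S$ of side $r\in[\delta,1]$. For $\theta\in[0,1]$, let $G_\theta\subset\R^m$ depend measurably on $\theta$ and be covered by at most $W$ cubes of side $\delta$. Then
\[
\int_0^1\nu(\Pi_\theta^{-1}G_\theta)\,d\theta\ll_{n,\epsilon}\delta^\eta\nu(\R^n)+\kappa W\delta^{m-\epsilon}.
\]
\end{lem}

\begin{proof}
We may assume that $\delta$ is small and, by linearity, that the ball is centred at $0$. It suffices to bound $\delta\sum_{\theta\in\Theta}\nu(\Pi_\theta^{-1}G_\theta)$ for each progression $\Theta=(a+\delta\mathbb Z)\cap[0,1]$. Let $X$ be the set of $x$ in the ball such that $\Pi_\theta x\in G_\theta$ for at least $\delta^{\eta-1}$ values $\theta\in\Theta$. The sum is at most $\delta^\eta\nu(\R^n)+2\nu(X)$.

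Put $\mu=(\nu|_X)*\psi_\delta$ and $\alpha=m-\epsilon/2$. Then $\mu$ gives mass $O(\kappa r^\alpha)$ to every ball of radius $r>0$. Let $\mathbb W$ consist, for each $\theta\in\Theta$, of the boxes of the tiling that meet the unit ball within distance $n\delta$ of $\Pi_\theta^{-1}G_\theta$. The maps $\Pi_\theta$ are uniformly bi-Lipschitz on the orthogonal complements of their kernels, so $\#\mathbb W\ll W/\delta$. Theorem \ref{GGWthm} with $10^{10n}\sqrt\eta=\epsilon/2$ now gives $\nu(X)\ll\kappa W\delta^{m-\epsilon}$.
\end{proof}

\subsection{Raising the Resolution}

We assume the hypotheses of Theorem \ref{curves}. A set of pairs $(t,f)$, depending on $\rho$, is called \emph{rare} if its product measure is $O(\rho^\eta)$ for some $\eta>0$. By (i), the event $\|f\|_{C^n}>\rho^{-\gamma}$ is rare for all fixed $n$ and $\gamma>0$.

For $\mathbf b=(b_1,\dots,b_q)$, a \emph{$\mathbf b$-box} in $(\R^m)^q$ is a product $Q_1\times\dots\times Q_q$, where $Q_i$ is a cell of the grid $\rho^{b_i}\mathbb Z^m$. The $i$-th factor corresponds to $J^mf_i$. We consider the following property.

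\medskip
\noindent{\bf Property $\mathcal P(\mathbf b)$:} Let $m\ge1$ and $\epsilon>0$ be arbitrary. For each $\rho$, let $E_t\subset(\R^m)^q$ be a union of $\mathbf b$-boxes, measurable in $t$, with $|E_t|\ll\rho^\epsilon$ uniformly in $t$. Then the event $J^mf(t)\in E_t$ is rare.
\medskip

Hypothesis (ii) gives $\mathcal P(1,\dots,1)$. We shall also use the fact that, for bounded $F$ and small $\ell$,
\begin{equation}\label{window}
\int_IF(t)\,dt=\int_{I'}\int_0^1F(t_0+\ell\theta)\,d\theta\,dt_0+O(\ell),\qquad I'=\{t_0:[t_0,t_0+\ell]\subset I\}.
\end{equation}

\begin{prop}\label{step}
If $\mathcal P(b_1,\dots,b_q)$ holds and $A\ge\max b_i$, then $\mathcal P(A,b_2,\dots,b_q)$ holds. Consequently $\mathcal P(A,\dots,A)$ holds for every $A\ge1$.
\end{prop}

\begin{proof}
The second assertion follows by applying the first to each coordinate in turn. To prove the first, write $f=(g,h)$ with $g=f_1$, and put $\delta=\rho^A$. If $q=1$, the factors corresponding to $h$ are omitted. Let $E_t$ be as in $\mathcal P(A,b_2,\dots,b_q)$, with $\epsilon<1$.

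Write $E_t=\bigcup_BE_{t,B}\times B$, where $B$ runs over $(b_2,\dots,b_q)$-boxes. The boxes $B$ with $|E_{t,B}|>\rho^{\epsilon/2}$ have total volume $O(\rho^{\epsilon/2})$. Outside a rare event we have $|J^mg(t)|\le\rho^{-\epsilon/(4m)}$, so $\mathcal P(\mathbf b)$ shows that it is rare for $J^mh(t)$ to lie in one of these boxes. We may therefore assume that
\begin{equation}\label{slices}
|E_{t,B}|\le\rho^{\epsilon/2}\qquad\text{for all $t$ and $B$.}
\end{equation}

We now choose the parameters, in the following order. Take an integer $k\ge m$ with $kb_1\ge Am$, and put $\ell=\rho^{\epsilon/(8k^2)}$. Then take an integer $n>k$ with $\ell^{n-m}\le\rho^{A+1}$, and put $\gamma=\epsilon/(32n)$.

Call $(t_0,f)$ \emph{good} if $\|f\|_{C^n}\le\rho^{-\gamma}$ and the $\mathbf b$-box $Q\times Q'\subset\R^n\times(\R^n)^{q-1}$ containing $J^nf(t_0)$ satisfies
\[
\mu_{n,t_0}(Q\times Q')\le\rho^{-\gamma}|Q||Q'|.
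\]
The boxes that violate this inequality have total volume at most $\rho^\gamma$. So by $\mathcal P(\mathbf b)$, the pairs that are not good are rare.

Fix $t_0\in I'$ and $Q'$, and restrict the underlying measure to the good $f$ with $J^nh(t_0)\in Q'$. Let $\nu$ be the image of this restriction under
\[
f\longmapsto x=\left(\ell^jg^{(j)}(t_0)\right)_{0\le j<n}.
\]
Let $S$ be a cube of side $r\in[\delta,1]$. If $x\in S$, then $g^{(j)}(t_0)$ lies in a given interval of length $r\ell^{-j}$. We use this for $j<k$, and we use $|g^{(j)}(t_0)|\le\rho^{-\gamma}$ for the other $j$. The cubes $Q$ that can occur thus have total volume $O(\rho^{-n\gamma}\ell^{-k^2}(r+\rho^{b_1})^k)$. Since $r^k\le r^m$ and $\rho^{kb_1}\le\delta^m\le r^m$, we obtain
\begin{equation}\label{frostman}
\nu(S)\ll|Q'|\,\rho^{-(n+1)\gamma-\epsilon/8}\,r^m.
\end{equation}

Let $t=t_0+\ell\theta$ with $\theta\in[0,1]$. By Taylor's theorem, $g^{(j)}(t)=\ell^{-j}P_x^{(j)}(\theta)+O(\delta)$ for $j<m$. In the same way, $J^mh(t)$ lies in one of $O(1)$ boxes $B$ that are determined by $Q'$ and $\theta$. By \eqref{slices}, the condition $J^mf(t)\in E_t$ therefore forces $\Pi_\theta x$ into a set $G_\theta$ that does not depend on $f$ and is covered by $O(\rho^{\epsilon/2}\delta^{-m})$ cubes of side $\delta$.

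We divide the support of $\nu$ into $O(\rho^{-n\gamma})$ pieces, each lying in a ball of radius $\frac12$. To each piece we apply Lemma \ref{projection}, with \eqref{frostman} and with $\epsilon/(8A)$ in place of $\epsilon$. This gives
\[
\int_0^1\nu(\Pi_\theta^{-1}G_\theta)\,d\theta\ll\delta^\eta\nu(\R^n)+|Q'|\,\rho^{\epsilon/4-(2n+1)\gamma}.
\]
Finally we sum over $Q'$. The masses $\nu(\R^n)$ add up to at most $1$, and the boxes $Q'$ that occur have total volume $O(\rho^{-n\gamma})$. So the sum is $O(\delta^\eta+\rho^{\epsilon/8})$, uniformly in $t_0$. By \eqref{window}, the event $J^mf(t)\in E_t$ is rare.
\end{proof}

\subsection{Smoothing}

Proposition \ref{step} says that $J^nf(t)$ avoids small sets. To pass from this to equidistribution, we use an $L^2$ estimate of the kind known as a velocity averaging lemma \cite{GLPS}.

\begin{proof}[Proof of Theorem \ref{curves}]
Put $\delta=\rho^A$, $\Delta=\rho^\beta$ and $\ell=\Delta^{1/(5m)}$. Choose $n$ with $\ell^{n-m}\le\rho^{A+2}$, and define $\gamma$ by $\rho^{qn\gamma}=\ell$.

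Let $w_t(z)$ be the sign of $\mu_{m,t}*(\psi_\delta-\psi_\Delta)(z)$ for $|z|\le\rho^{-\gamma}$, and let it be $0$ elsewhere. Put $v_t=w_t*(\psi_\delta-\psi_\Delta)$. By (i), the integral in the theorem equals
\[
\int_I\E\,v_t(J^mf(t))\,dt+O(\rho^\gamma).
\]
The function $v_t$ is bounded and has Lipschitz constant $O(1/\delta)$. Since $\widehat{\psi_\delta}(\xi)-\widehat{\psi_\Delta}(\xi)\ll\min(1,\Delta|\xi|)$, it also satisfies
\begin{equation}\label{sobolev}
\int|\widehat{v_t}(\xi)|^2(1+|\xi|)^{-1/m}\,d\xi\ll\Delta^{1/m}\|w_t\|_2^2\ll\ell^5\rho^{-qm\gamma}.
\end{equation}
For $t_0\in I'$ and $x\in(\R^q)^n$ we define
\[
H_{t_0}(x)=\frac1\ell\int_0^\ell v_{t_0+\tau}(\Pi_\tau x)\,d\tau.
\]
If $\|f\|_{C^n}\le\rho^{-\gamma}$, then $J^mf(t_0+\tau)=\Pi_\tau J^nf(t_0)+O(\rho\delta)$ for $0\le\tau\le\ell$. By \eqref{window}, it therefore suffices to show that the event $|H_{t_0}(J^nf(t_0))|\ge\ell$ is rare. We claim that
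\begin{equation}\label{L2}
\int_{\max|x_j|\le2\rho^{-\gamma}}|H_{t_0}(x)|^2\,dx\ll\ell^3.
\end{equation}
Assume this for the moment. The function $H_{t_0}$ varies by $O(\rho)=o(\ell)$ on cubes of side $\rho^{A+1}$. So the grid cubes of that side which meet the set $\{\max|x_j|\le\rho^{-\gamma},\ |H_{t_0}(x)|\ge\ell\}$ have total volume $O(\ell)$. Property $\mathcal P(A+1,\dots,A+1)$ then completes the proof.

To prove \eqref{L2}, write $x=(x',y,x'')$ with $x'=(x_0,\dots,x_{m-1})$ and $y=x_m$, and fix $x''$. The map $U_\tau x'=\Pi_\tau(x',0,0)$ has determinant $1$, and both it and its inverse are bounded. The polynomials $\theta^m$ and $\theta^m-(\theta-\tau)^m$ have the same derivatives of order less than $m$ at $\tau$. Hence
\[
\Pi_\tau(x',y,0)=U_\tau(x'+\Gamma(\tau)y),\qquad\Gamma_j(\tau)=-\frac{(-\tau)^{m-j}}{(m-j)!}\quad(0\le j<m).
\]
It follows that $H_{t_0}(x)=\ell^{-1}\int_0^\ell V_\tau(x'+\Gamma(\tau)y)\,d\tau$, where $V_\tau(x')=v_{t_0+\tau}(\Pi_\tau(x',0,x''))$. The function $V_\tau$ also satisfies the final bound in \eqref{sobolev}.

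For $\xi\in(\R^q)^m$ put $p_\xi(\tau)=\sum_j\Gamma_j(\tau)\xi_j\in\R^q$. We apply Plancherel's theorem in $x'$ and then integrate over $y$. This gives
\[
\iint|H_{t_0}|^2e^{-\rho^{2\gamma}|y|^2}dx'\,dy\ll\frac{\rho^{-q\gamma}}{\ell^2}\int\!\!\int_0^\ell\!\!\int_0^\ell\left|\widehat{V_\tau}(\xi)\widehat{V_{\tau'}}(\xi)\right|e^{-|p_\xi(\tau)-p_\xi(\tau')|^2/4}\,d\tau\,d\tau'\,d\xi.
\]
Some component of $p_\xi$ is a polynomial of degree at most $m$ with a non-constant coefficient of size $\gg|\xi|$. By the Remez inequality, the set of $\tau'\in[0,1]$ with $|p_\xi(\tau')-z|\le r$ has measure $O((r/|\xi|)^{1/m})$, uniformly in $z$. Thus
\[
\int_0^1e^{-|p_\xi(\tau')-z|^2/4}\,d\tau'\ll(1+|\xi|)^{-1/m}.
\]
By the inequality $2|ab|\le|a|^2+|b|^2$ and \eqref{sobolev}, the double integral of $|H_{t_0}|^2$ above is $O(\ell^4\rho^{-q(m+1)\gamma})$. Integration over $x''$ gives $O(\ell^4\rho^{-qn\gamma})=O(\ell^3)$, which is \eqref{L2}.
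\end{proof}

\section{Proof of Theorems \ref{main} and \ref{vertical}}\label{proof-main}

We work in either family, with $I=[0,1]$ in the vertical one. Let $\rho=(\log N)^{-1/2}$, so that $\delta=\rho^{2A}$, and put $\Delta=\rho^{1/(4m+2)}$. Let $\mu_t$ be the law of $J^mR(\sigma+it,\omega)$, and let $\nu_t=\nu_{m,\sigma+it}$.

Consider the curve $f(t)=R(\sigma+it,\omega)$ in $\R^2$. Its derivatives in $t$ differ from the derivatives in $s$ by powers of $i$, and these preserve cubes. By Lemma \ref{short} and Corollary \ref{coarse}(a), it satisfies the hypotheses of Theorem \ref{curves}. Hence
\[
\int_I\|\mu_t*(\psi_\delta-\psi_\Delta)\|_1\,dt\ll\rho^\eta.
\]

By Corollary \ref{coarse}(b) and the bound on the gradient of $M_{m,s}$, we have the pointwise estimate
\[
\mu_t*\psi_\Delta-\nu_t*\psi_\delta\ll\rho^{1/2}\Delta^{-2m}+\Delta\ll\Delta.
\]
Both measures have bounded first moments. So for any $X\ge1$, the $L^1$-norm of this difference is $O(\Delta X^{2m}+1/X)$. Taking $X=\Delta^{-1/(2m+1)}$, we conclude that
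\[
\int_I\|(\mu_t-\nu_t)*\psi_\delta\|_1\,dt\ll\rho^c.
\]
By \eqref{approx}, replacing $R$ by $\log L$ changes $\mu_t*\psi_\delta$ by $O(Y^{-c}/\delta+N^{-c})$ in $L^1$. This proves Theorem \ref{main}.

In the vertical family $\nu_t$ does not depend on $t$, and for $t\in[0,1]$ the laws of $\tau$ and $\tau+t$ differ by $O(1/N)$ in total variation. So the integral over $t$ may be removed, and Theorem \ref{vertical} follows. \qed

\begin{proof}[Proof of Corollaries \ref{cor-twists} and \ref{cor-zeta}]
It suffices to treat each integer $A\ge1$. Put $N_j=\exp(2^j)$ and $\delta_j=2^{-jA}$. Let $\mu_{j,t}$ be the law of $\frac{L'}{L}(1+it,\pi\otimes\chi_D)$ for $D\in\F(N_j)$.

The bounds of Theorem \ref{main} are summable over $j$. Hence, for almost every $(t,z)$, the numbers $\mu_{j,t}*\psi_{\delta_j}(z)$ tend to the density of the model at $z$. If this density is positive, then for all large $j$ some $D\in\F(N_j)$ gives a value within $\delta_j$ of $z$. For $N_j\le N<N_{j+1}$ we have $\delta_j\le(2/\log N)^A$. Together with Lemma \ref{positive}, this proves Corollary \ref{cor-twists}.

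The same argument, with Theorem \ref{vertical}, proves Corollary \ref{cor-zeta} for $\log\zeta$ in place of $\zeta$. The map $J^mF\mapsto J^me^F$ is locally Lipschitz, so it takes null sets to null sets, and its image is $\{z_0\ne0\}$. The result for $\zeta$ follows.
\end{proof}

\section{Proof of Theorem \ref{disc}}\label{proof-disc}

We may assume that $\epsilon$ is small. Put $U=(\log N)^{\sigma-\epsilon}$. For $\xi\in\C$ and $s\in K$ we set
\[
g_{\xi,s}=\exp\left(i\Re\left(\xi R'(s,\chi_D)\right)\right),\qquad\Phi(\xi,s)=\E g_{\xi,s}.
\]
For $|\xi|>U$ we cannot evaluate $\Phi(\xi,s)$. However, we can show that nearby functions $g_{\xi,s}$ are almost orthogonal, so that few of them correlate with the constant function.

\begin{lem}\label{bessel}
If $\Sigma\subset\{|\xi|\ge U\}$ is a line segment of length $U$, then
\[
\int_\Sigma\iint_K|\Phi(\xi,s)|\,d^2s\,|d\xi|\ll U^{-\frac12+\epsilon}.
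\]
\end{lem}

\begin{proof}
Let $\Xi=\min_\Sigma|\xi|$. Divide $K$ into $O(\Xi^2U^{2\epsilon-2})$ sets $K'$ of diameter at most $U^{1-\epsilon}/\Xi$. For $(\xi,s)$ and $(\xi',s')$ in $\Sigma\times K'$ we have
\[
\xi'R'(s',\omega)-\xi R'(s,\omega)=\sum_n\frac{b(n)\lambda_\pi(n)\omega(n)}{n^s},\qquad b(n)=\Lambda(n)\phi\left(\frac nY\right)\left(\xi-\xi'n^{s-s'}\right).
\]
Put $Q(y)=(\xi-\xi')y-\xi'(s-s')y^2$, so that
\[
u=\|Q\|\asymp|\xi-\xi'|+\Xi|s-s'|\ll U.
\]
Since $|s-s'|\le U^{-\epsilon}$, we have $b(n)\ll u(\log n)^2$ for all $n$, and $b(p)=Q(\log p)+O(u^{1-\epsilon/2})$ for $p\le u^5$. Propositions \ref{compare} and \ref{decay} therefore give
\[
\E\left[g_{\xi',s'}\overline{g_{\xi,s}}\right]\ll\left(1+|\xi-\xi'|+\Xi|s-s'|\right)^{-4}.
\]
The integral of the right-hand side over $(\xi',s')\in\Sigma\times K'$ is $O(\Xi^{-2})$. By Schur's test, the operator $a\mapsto\int_{\Sigma\times K'}a(\xi,s)g_{\xi,s}$ has norm $O(1/\Xi)$ between the $L^2$ spaces. Applying its adjoint to the constant function $1$, we get $\int_{\Sigma\times K'}|\Phi|^2\ll\Xi^{-2}$. Summing over $K'$ gives $\int_{\Sigma\times K}|\Phi|^2\ll U^{2\epsilon-2}$, and the lemma follows by the Cauchy--Schwarz inequality.
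\end{proof}

\begin{proof}[Proof of Theorem \ref{disc}]
Put $Z=(\log N)^2$ and $H=Z^2$. By Lemma \ref{short}, we may restrict to rectangles $\mathcal R=I_1\times I_2\subset[-Z,Z]^2$ at the cost of $O(1/Z)$. As the model has bounded density, we may replace $\frac{L'}{L}(s,\pi\otimes\chi_D)$ by $R'(s,\chi_D)$ at the same cost.

Let $S_j^-\le\mathbf 1_{I_j}\le S_j^+$ be Selberg's functions \cite{Va}. They satisfy $\|S_j^+-S_j^-\|_1\ll1/H$, and their Fourier transforms are supported in $[-H,H]$. We have
\[
S_1^-\otimes S_2^++S_1^+\otimes S_2^--S_1^+\otimes S_2^+\le\mathbf 1_{\mathcal R}\le S_1^+\otimes S_2^+,
\]
and the two outer functions differ by $O(Z/H)$ in $L^1$. Let $\Phi_{\mathrm{rand}}$ be defined like $\Phi$, with $\frac{L'}{L}(s,\pi,\X)$ in place of $R'(s,\chi_D)$. Fourier inversion gives
\[
\mathbb{D}_s(N)\ll\frac1Z+\int_{-H}^H\int_{-H}^H\left|(\Phi-\Phi_{\mathrm{rand}})(u+iv,s)\right|\min\left(Z,\frac1{|u|}\right)\min\left(Z,\frac1{|v|}\right)du\,dv.
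\]

The square $|u|,|v|\le U$ contributes $O(1/Z)$, by Proposition \ref{compare} and Lemma \ref{short}. Outside this square $\Phi_{\mathrm{rand}}$ contributes $O(1/Z)$, by Proposition \ref{decay}. In the region $|u|>U$ we fix $v$, divide the range of $u$ into segments of length $U$, and apply Lemma \ref{bessel}. The region $|v|>U$ is treated in the same way. We obtain
\[
\iint_K\mathbb{D}_s(N)\,d^2s\ll\frac1Z+\log(ZH)\sum_{1\le j\le H}\frac{U^{-\frac12+\epsilon}}{jU}\ll U^{-\frac32+\epsilon}(\log\log N)^2.
\]
Since $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{small}}\label{proof-small}

Let $K$ be a closed rectangle in the interior of an admissible rectangle $K^+$. Put $\rho=(\log N)^{-1/2}$, $\Delta=\rho^{1/4}$ and $\delta=(\log N)^{-A}$, where $A\ge1$. We write
\[
R(s)=R(s,\chi_D),\qquad u(s)=\Re R'(s)-x,\qquad\|R\|_n=\max_{j\le n}\sup_{K^+}|R^{(j)}|.
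\]
All moments of $\|R\|_n$ are bounded. Hence there is $Z\to\infty$ with $Z=\rho^{-o(1)}$ and $\PP(\|R\|_3>Z)\le\rho$. We put $h=1/(10Z)$.

Let $s_0\in K$. Let $\mathcal B$ be the event that \eqref{approx} holds on $K^+$ and that
\[
\|R\|_3\le Z,\qquad|R''(s_0)-1|\le\tfrac14,\qquad|u(s_0)|\le\tfrac h{10}.
\]
On $\mathcal B$ we have $|R''-1|\le\frac25$ throughout the square $s_0+h[-1,1]^2$. Thus $|u(s_0+iht)|\le h/2$ for $|t|\le1$, and the horizontal derivative of $u$ is at least $\frac35$ on the square. So there is a unique $f(t)\in(-1,1)$ with
\begin{equation}\label{level}
u\left(s_0+h(f(t)+it)\right)=0.
\end{equation}
We shall apply Theorem \ref{curves} to $f$, with $q=1$, on the interval $I=[-\frac1{50},\frac1{50}]$ and the measure space $\mathcal B$. Implicit differentiation gives $\|f\|_{C^n}\ll(1+\|R\|_{n+1})^C$, so hypothesis (i) holds.

To verify (ii), fix $t$, a cube $Q\subset\R^n$ of side $\rho$, and a small $\gamma>0$. Here $C$ will depend only on $n$. We discard the event $\|R\|_{n+1}>\rho^{-\gamma}$, which has probability $O(\rho^n)$. Fix one remaining curve $f_0$ with $J^nf_0(t)\in Q$, if there is one, and put $w(\tau)=s_0+h(f_0(\tau)+i\tau)$. For any remaining $D$ with $J^nf(t)\in Q$, we differentiate \eqref{level} and replace $J^nf(t)$ by $J^nf_0(t)$. This gives
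\[
\frac{d^j}{d\tau^j}u(w(\tau))\Big|_{\tau=t}\ll\rho^{1-C\gamma}\qquad(0\le j<n).
\]
The left-hand side is $\Re\left(w'(t)^jR^{(j+1)}(w(t))\right)$ plus a real affine function of the lower derivatives of $R$ at $w(t)$. All coefficients are $O(\rho^{-C\gamma})$ and do not depend on $D$, and $|w'(t)|\ge h$. So $J^{n+1}R(w(t))$ lies in a fixed set whose $\rho$-neighbourhood has volume $O(h^{-n^2}\rho^{n-C\gamma})$. Since $h=\rho^{o(1)}$ and $\gamma$ is arbitrary, Corollary \ref{coarse}(a) gives (ii).

Next let $y,t\in I$ and $s=s_0+h(y+it)$. Suppose that \eqref{approx} holds and that
\[
\|R\|_3\le Z,\qquad|R''(s)-1|\le\tfrac18,\qquad|u(s)|\le\tfrac14h\Delta.
\]
Then $\mathcal B$ occurs and $|f(t)-y|\le\Delta/2$. By Corollary \ref{coarse}(b) with $n=3$ and Lemma \ref{positive}, these conditions hold with probability at least $ch\Delta-O(\rho^{1/2})\gg h\Delta$. So the law $\mu_t$ of $f(t)$ satisfies $\mu_t*\psi_\Delta(y)\gg h$.

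By Theorem \ref{curves}, it follows that $\mu_t*\psi_\delta(y)>0$ for all $(y,t)\in I^2$ outside a set of measure $O(\rho^\eta/h)=O(\rho^{\eta/2})$. At each of the corresponding points $s$, some $D\in\mathcal B$ has $|u(s)|\le\delta$. By \eqref{approx}, we then have
\begin{equation}\label{hit}
\min_{D\in\F(N)}\left|\Re\frac{L'}{L}(s,\pi\otimes\chi_D)-x\right|\le2\delta.
\end{equation}

Finally, we cover $K$ by $O(h^{-2})$ squares $s_0+hI^2$. The argument allows $s_0$ to depend on $N$, so we may apply it to the square on which \eqref{hit} fails most often. Thus \eqref{hit} holds on $K$ outside a set of measure $O((\log N)^{-c})$. The theorem follows from the Borel--Cantelli lemma along $N_j=\exp(2^j)$, as in the proof of Corollary \ref{cor-twists}. \qed

\end{document}
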